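# Maximin Estimation in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maximin estimation protects a regression fit against heterogeneity between groups, but the known algorithms are polynomially slower than those for pooled least squares. We show that, for $n$ observations on $p$ features grouped in any way, the hard maximin estimator and every soft maximin estimator can be computed to high accuracy in $\tilde O(np+p^{2.5})$ operations. This is nearly linear in the size of a dense design once $n\ge p^{1.5}$. The proof reduces the problem to polylogarithmically many least absolute deviation regressions with only one additional variable. The same bound holds for convex quadratically constrained programming.

A second algorithm computes the hard maximin estimator in time nearly linear in the number of nonzero design entries, plus $p$ per group and a polynomial in $p$. It also solves second-order cone programs with many cones in nearly linear time.

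*Keywords:* heterogeneous data, maximin effects, convex optimization, randomized algorithms

## 1 Introduction

This paper concerns the cost of fitting one robust regression model to data that fall into heterogeneous groups. Such data tend to be large, so we look for algorithms that take little longer than reading them.

Suppose that $n$ observations on $p$ features are divided into $G$ groups, with
$$Y_g=X_gb_g+\varepsilon_g,\qquad X_g\in\mathbb R^{n_g\times p},\quad g=1,\dots,G.$$
Both the effects $b_g$ and the designs $X_g$ may vary between groups. Meinshausen and Bühlmann (2015) proposed choosing the single coefficient vector that maximizes the smallest explained variance among the groups. The difficulty of this nonsmooth problem has motivated substitutes. These include magging (Bühlmann and Meinshausen, 2016) and the soft maximin estimator of Lund, Mogensen and Hansen (2018), in which a parameter $\zeta$ moves the fit from pooled least squares to hard maximin.

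Pooled least squares can be solved to high accuracy in time nearly linear in the data, plus a polynomial in $p$ (Clarkson and Woodruff, 2013). To our knowledge, no such bound was known for maximin estimation with groups of arbitrary size. The standard interior point bound is about $\sqrt G$ Newton steps, and cutting plane methods make about $p$ passes over the data. The recent method of Manoj and Patel (2026) solves about $\min\{p,G\}^{1/3}\epsilon^{-2/3}$ weighted least squares problems to reach relative accuracy $\epsilon$.

We remove these polynomial factors. Linear programs with many constraints and few variables can already be solved in nearly linear time. The obstacle to using this is that each group contributes a Euclidean norm, and no polytope with few facets approximates a high-dimensional ball well. We instead inscribe a randomly rotated cube in each ball. Every point of the cube is then safe to use. The one point that must be available, the step to the optimum, lies in the cube after being shortened by a logarithmic factor.

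Section 2 defines the estimators and states the main result. Section 3 gives the reduction for general group losses, followed by a second algorithm for sparse designs and conic losses. Section 4 relates the results to earlier work. Proofs are in Appendix A.

## 2 Maximin estimation

The negative empirical explained variance in group $g$ is
$$h_g(\beta)=\frac1{n_g}\big(\|X_g\beta\|^2-2Y_g^\top X_g\beta\big).\tag{1}$$
Let $\mathrm{lse}_\zeta(x)=\zeta^{-1}\log\sum_ge^{\zeta x_g}$ for $0<\zeta<\infty$, and let $\mathrm{lse}_\infty(x)=\max_gx_g$. With $h=(h_1,\dots,h_G)$ and $J(\beta)=\lambda\|\beta\|_1$, $\lambda\ge0$, we minimize
$$F_\zeta(\beta)=\mathrm{lse}_\zeta(h(\beta))+J(\beta),\qquad \beta\in\Omega=[-R,R]^p,\tag{2}$$
where $R\ge1$. Finite $\zeta$ gives the soft maximin estimator, and $\zeta=\infty$ gives the hard one. Write $F^*$ for the minimum and $\beta^*$ for a minimizer. For $\epsilon\in(0,1)$, an *$\epsilon$-solution* is a point $\beta\in\Omega$ with $F_\zeta(\beta)\le F^*+\epsilon$.

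The radius $R$ will enter only logarithmically, so the box can be made large enough to be inactive. For instance, comparison with $\beta=0$ shows that an unconstrained minimizer satisfies $\lambda\|\beta\|_1\le\max_g\|Y_g\|^2/n_g$.

We count operations on real numbers, including elementary functions and random draws. Let $W\ge2$ bound $n$, $p$, $R$, $\lambda$, the absolute values of the data and, for finite $\zeta$, both $\zeta$ and $1/\zeta$. The notation $\tilde O$ hides a fixed power of $\log(W/\epsilon)$. *Polynomially large* and *polynomially small* refer to fixed powers of $W/\epsilon$. Our algorithms succeed with probability at least $2/3$, which can be amplified by repetition.

**Theorem 1.** *For all designs, responses and group sizes, all $\lambda\ge0$ and all $\zeta\in(0,\infty]$, an $\epsilon$-solution of (2) can be computed in*
$$\tilde O(np+p^{2.5})$$
*operations.*

No rank or conditioning assumption is needed. The theorem also allows a constant to be added to each $h_g$, and so covers the worst-group mean squared error.

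Conversely, maximin estimation contains linear feasibility in the same dimensions. Let $x_1,\dots,x_n$ and $u$ be unit vectors with $x_i^\top u\ge\gamma>0$ for all $i$. Make each $x_i$ a group with response $1$, and take $\lambda=0$. Then $F_\infty(u)\le-\gamma$, so every $\gamma/2$-solution satisfies all the inequalities $x_i^\top\beta>0$.

## 3 Computational properties

We work with general differentiable convex losses $h_g$. For $\beta,\beta+\delta\in\Omega$ put
$$r_g(\delta)=h_g(\beta+\delta)-h_g(\beta)-\nabla h_g(\beta)^\top\delta .$$
Assume that we know matrices $B_g\in\mathbb R^{n_g\times p}$ and a number $\kappa\ge1$ such that, for all such $\beta$ and $\delta$,
$$\kappa^{-1}\|B_g\delta\|^2\le r_g(\delta)\le\|B_g\delta\|^2.\tag{3}$$
Here $n_g\ge1$ and $n=\sum_gn_g$. We also assume that $\kappa$, the entries of $B_g$, and the values and gradients of $h_g$ on $\Omega$ are bounded by a fixed power of $W$.

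The loss (1) satisfies (3) with $B_g=X_g/\sqrt{n_g}$ and $\kappa=1$. The group divergences of Lund et al. (2018) satisfy it when their generating function is smooth and strongly convex.

Let $\bar n_g$ be the least power of two that is at least $n_g$, and pad $B_g$ with zeros to $\bar n_g$ rows. Let $H_g$ be the Walsh–Hadamard matrix of this order, with entries $\pm1$, and let $D_g$ be diagonal with independent random signs. Denote the rows of $H_gD_gB_g$ by $z_{gi}^\top$. The fast Hadamard transform computes all of them in $\tilde O(np)$ operations. Their use rests on the following standard fact (see Ailon and Chazelle, 2009).

**Lemma 1.** *Let $L=2\log(16n)$.*

*i) For all $g$ and $\delta$, $\ \bar n_g^{-1}\sum_i(z_{gi}^\top\delta)^2=\|B_g\delta\|^2$.*

*ii) For each fixed $\delta$, with probability at least $3/4$, $\ (z_{gi}^\top\delta)^2\le L\|B_g\delta\|^2$ for all $g$ and $i$.*

We apply i) to the step that the algorithm takes, which depends on the signs. We need ii) only for the step to the optimum, which does not.

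### 3.1 Solution algorithm

Let $a\le1/4$ and $A\ge1$ be integer powers of two. Let $\sigma$ be the piecewise linear interpolant of $y^2$ at $0,\pm a,\pm2a,\pm4a,\dots,\pm A$, with its outer pieces extended linearly. It is convex and has $O(\log(A/a))$ pieces. The chord over $[t,2t]$ is $3ty-2t^2\le\frac98y^2$, so
$$y^2\le\sigma(y)\le\tfrac98y^2+a^2,\qquad |y|\le A.\tag{4}$$

A *hinge program* minimizes, over a polytope, an affine function plus a sum of positive parts of affine functions. Given the current point $\beta\in\Omega$, we construct a hinge program in $(\delta,\tau)\in\mathbb R^{p+1}$. It always includes the constraints $\beta+\delta\in\Omega$ and $|\tau|\le U$, for a large number $U$.

For $\zeta=\infty$, minimize $M(\delta,\tau)=\tau+J(\beta+\delta)$ subject to
$$h_g(\beta)+\nabla h_g(\beta)^\top\delta+\sigma(z_{gi}^\top\delta)\le\tau\qquad\text{for all }g,i.\tag{5}$$
Each constraint in (5) amounts to one linear inequality per piece of $\sigma$.

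For finite $\zeta$, define
$$w_g=\frac{e^{\zeta h_g(\beta)}}{\sum_je^{\zeta h_j(\beta)}},\qquad v_g=\zeta\nabla h_g(\beta)^\top\delta-\tau,\qquad y_{gi}=\sqrt\zeta\,z_{gi}^\top\delta .$$
Given $\Lambda\ge1$, call a group *heavy* if $w_g\ge e^{-\Lambda}$ and *light* otherwise. With $\bar v=\max\{v,-1/4\}$, put
$$\chi(v,y)=1+\bar v+\sigma(\bar v)+8(2-v)\,\sigma\Big(\frac y{2-v}\Big).$$
This piecewise linear function stands in for $e^{v+y^2}$. Minimize
$$M(\delta,\tau)=\mathrm{lse}_\zeta(h(\beta))+J(\beta+\delta)+\frac1\zeta\Big(\tau-1+Ge^{-\Lambda/2}+\sum_{g\text{ heavy}}\frac{w_g}{\bar n_g}\sum_i\chi(v_g,y_{gi})\Big)\tag{6}$$
subject to, for all $g$ and $i$,
$$v_g+\sigma(y_{gi})\le\begin{cases}1,&g\text{ heavy},\\ \frac12\log(1/w_g),&g\text{ light}.\end{cases}\tag{7}$$

**Proposition 1.** *Let $\xi>0$ be polynomially small. One can choose $a,A,U$ and $\Lambda=O(\log(W/\xi))$ so that the problem above is a hinge program with $\tilde O(n+p)$ terms and constraints and polynomially large coefficients. The point $(-\beta,U-1)$ satisfies every constraint with slack at least one. Moreover, with $\theta=1/(100\kappa L+2\Lambda)$:*

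*i) Every feasible point satisfies $F_\zeta(\beta+\delta)\le M(\delta,\tau)$.*

*ii) With probability at least $3/4$, $\ \min M\le(1-\theta)F_\zeta(\beta)+\theta F^*+\xi$.*

Thus one hinge program closes a fraction $\theta$ of the optimality gap, however ill-conditioned the data are.

> **Algorithm 1.** Start from $\beta=0$ and repeat $K$ times:
>
> 1. Draw new signs and construct the hinge program at $\beta$.
> 2. Find a feasible $(\delta,\tau)$ whose value is within $\xi$ of the minimum.
> 3. Replace $\beta$ by $\beta+\delta$ if this lowers $F_\zeta$.

Step 2 can be carried out by one least absolute deviation (LAD) regression.

**Proposition 2.** *Under (3), Algorithm 1 finds an $\epsilon$-solution with $K=\tilde O(\kappa)$. Each round uses $O(1)$ evaluations of each $h_g$ and its gradient, $\tilde O(np+p^2)$ further operations, and one LAD regression. This regression has $\tilde O(n+p)$ rows, $p+1$ columns and polynomially large entries, and it is solved to polynomially small additive error.*

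Theorem 1.2 of van den Brand et al. (2021) states the following. For $Z\in\mathbb R^{m\times d}$ and $b\in\mathbb R^m$ with entries bounded by $W'$, a point within $\xi$ of minimizing $\|Zx-b\|_1$ can be found with high probability in $(md+d^{2.5})\log(W'/\xi)$ operations, up to polylogarithmic factors. Together with Proposition 2, this proves Theorem 1. Any faster LAD solver improves Theorem 1 accordingly.

The reduction also applies to convex quadratically constrained programs.

**Corollary 1.** *Let $q_g(\beta)=\|B_g\beta\|^2+\ell_g(\beta)$, where the $\ell_g$ are affine and the $B_g$ have $n$ rows in total. Suppose that*
$$\min\{c^\top\beta:\ \beta\in\Omega,\ q_g(\beta)\le0\text{ for all }g\}$$
*is feasible, with value $\mathrm{OPT}$. In $\tilde O(np+p^{2.5})$ operations one can find $\beta\in\Omega$ with $c^\top\beta\le\mathrm{OPT}+\epsilon$ and $\max_gq_g(\beta)\le\epsilon$.*

### 3.2 Sparse designs and conic losses

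Rotation destroys sparsity, such as that of a spline design. Condition (3) also excludes unsquared norms. A different algorithm handles both, at the price of a larger polynomial in $p$. Write $\mathrm{nnz}$ for the number of nonzero entries.

**Theorem 2.** *Suppose each $h_g$ has one of the forms*
$$\|B_g\beta\|^2+\ell_g(\beta)\qquad\text{or}\qquad\|B_g\beta-y_g\|+\ell_g(\beta),$$
*with $\ell_g$ affine. Put $c_g=\mathrm{nnz}(B_g)+n_g+p$ and $N=\sum_gc_g$. An $\epsilon$-solution for $F_\infty$ can be computed in*
$$\tilde O\big(N+p^5\max_gc_g\big)$$
*operations.*

The penalty used for Corollary 1 turns this into the same bound for second-order cone programs. The time is nearly linear whenever no cone accounts for more than a fraction $p^{-5}$ of $N$.

The algorithm works with a growing subset of the groups and must repeatedly identify the other groups that are violated. It selects its iterates by minimizing an average of barrier functions over a random sample of groups. This forces the iterates to move so little, as seen by a typical group, that such a group is inspected only polylogarithmically many times.

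For the loss (1), large groups can first be compressed. Let $X$ be the stacked design.

**Corollary 2.** *For the loss (1), an $\epsilon$-solution of the hard maximin problem can be computed in*
$$\tilde O\big(\mathrm{nnz}(X)+n+Gp+p^7\big)$$
*operations. For every $\zeta\in(0,\infty]$, the bound in Theorem 1 improves to $\tilde O\big(\mathrm{nnz}(X)+n+p\sum_g\min\{n_g,p\}+p^{2.5}\big)$.*

## 4 Discussion

Lund et al. (2018) gave both a computational and a statistical reason for softening the maximum. On dense data with $n\ge p^{1.5}$, Theorem 1 puts every value of $\zeta$ within logarithmic factors of the input size. In this asymptotic sense, $\zeta$ can be chosen on statistical grounds alone. We have not implemented the algorithms and do not claim that they outperform proximal gradient methods in practice.

The closest work on the same problem is Manoj and Patel (2026). Their method has a polynomial dependence on $1/\epsilon$ and a factor $\min\{p,G\}^{1/3}$ in the number of least squares solves. The classical high-accuracy alternatives are interior point methods (Nesterov and Nemirovskii, 1994) and cutting plane methods (Vaidya, 1996).

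Nearly linear time for tall dense linear programs is due to van den Brand et al. (2020, 2021). Liu et al. (2025) extended it to sums of convex functions of blocks of bounded size, in time $\tilde O(np+p^6\sqrt n)\le\tilde O(np+p^{11})$. Their bound depends polynomially on the block size, which here is the group size. They do, however, allow losses that we do not cover.

Ben-Tal and Nemirovski (2001) approximate second-order cones by projections of polyhedra. This adds at least order $n$ variables and so loses the advantage of $p\ll n$. Sequences of inner linear approximations were used for semidefinite programs by Ahmadi and Hall (2017). Obtaining high accuracy from a crude model of the remainder is the idea of iterative refinement (Adil et al., 2019). What is new in Algorithm 1 is a random inner model, in essentially the original variables, that guarantees inverse-polylogarithmic progress.

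Theorem 2 uses the reweighting scheme of Clarkson (1995). It also detects large changes with sketches over dyadic time intervals, as in van den Brand et al. (2020) and Liu et al. (2025). Those papers obtain stability by following a central path. Here stability comes from the sampled barrier, through inequality (12) below.

We have not obtained the term $p^{2.5}$ for general second-order cones, or the first bound of Corollary 2 for finite $\zeta$. Removing the term $Gp$ would give an input-sparsity algorithm for linear feasibility.

## Appendix A. Proofs

**Proof of Lemma 1.** Part i) follows from $H_g^\top H_g=\bar n_gI$. For ii), $z_{gi}^\top\delta$ is a sum of the coordinates of $B_g\delta$ with independent random signs. By Hoeffding's inequality, its square exceeds $L\|B_g\delta\|^2$ with probability at most $2e^{-L/2}=1/(8n)$. There are fewer than $2n$ pairs $(g,i)$. ∎

**Proof of Proposition 1.** Choose $A$ to bound all $|z_{gi}^\top\delta|$ and, for finite $\zeta$, all $|y_{gi}|$ whenever $\beta+\delta\in\Omega$. Since $\sigma\le A^2$ on $[-A,A]$, we can then choose $U$, independently of $a$, so that $(-\beta,U-1)$ has the stated slack. We also take $U$ large enough that the comparison points below satisfy $|\tau|\le U$. Both $A$ and $U$ can be bounded by fixed powers of $W$.

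To see that (6) has the required form, note that $v+\sigma(v)$ is increasing on $[-1/4,\infty)$. Hence $\bar v+\sigma(\bar v)$ is a convex piecewise linear function of $v$, and so is a constant plus a sum of positive parts. Also, there are coefficients $\pi_j\ge0$ and knots $t_j\ge0$ such that, for $s>0$,
$$s\,\sigma(y/s)=\sum_j\pi_j\big[(y-t_js)_++(-y-t_js)_+\big].$$
For heavy groups, (7) gives $2-v_g\ge1$, so this identity applies on the feasible set. We choose $a$ polynomially small below, which gives the stated size.

Put $\delta^*=\beta^*-\beta$. For part ii), we assume the event of Lemma 1 ii) for $\delta^*$. By (3), it implies
$$(z_{gi}^\top\delta^*)^2\le\kappa L\,r_g(\delta^*)\qquad\text{for all }g,i.\tag{8}$$

*The case $\zeta=\infty$.* Take $\Lambda=1$ and $a^2\le\xi$. By (3), Lemma 1 i) and (4),
$$r_g(\delta)\le\|B_g\delta\|^2\le\max_i\sigma(z_{gi}^\top\delta).$$
This proves i). Since $\frac98\theta\kappa L\le1$, (4) and (8) give $\sigma(\theta z_{gi}^\top\delta^*)\le\theta r_g(\delta^*)+\xi$. At $\delta=\theta\delta^*$, the left side of (5) is therefore at most
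$$(1-\theta)h_g(\beta)+\theta h_g(\beta^*)+\xi .$$
Taking the maximum over $g,i$ and using convexity of $J$ proves ii).

*The case $\zeta<\infty$, part i).* Since $\log x\le x-1$,
$$\begin{aligned}\zeta\,\mathrm{lse}_\zeta(h(\beta+\delta))-\zeta\,\mathrm{lse}_\zeta(h(\beta))&=\tau+\log\sum_gw_ge^{v_g+\zeta r_g(\delta)}\\&\le\tau-1+\sum_gw_ge^{v_g+\zeta r_g(\delta)}.\end{aligned}\tag{9}$$
Fix a feasible point and a group. Write $v=v_g$ and $q=\bar n_g^{-1}\sum_iy_{gi}^2$, so that $\zeta r_g(\delta)\le q$.

If the group is light, (4) and (7) give $w_ge^{v+q}\le\sqrt{w_g}\le e^{-\Lambda/2}$.

If it is heavy, put $s=2-v\ge1$. Then $y_{gi}^2\le s$, so $q\le s$ and $|y_{gi}/s|\le1$. Convexity of the exponential on $[v,2]$ gives
$$e^{v+q}\le e^v+e^2\frac qs\le1+\bar v+\bar v^2+\frac{8q}s\le\frac1{\bar n_g}\sum_i\chi(v,y_{gi}).$$
Here we used (4) and the bound $e^x\le1+x+x^2$ for $x\le1$. Substituting in (9) proves i).

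*The case $\zeta<\infty$, part ii).* Let $\tau^*$ be the left side of (9) at $\delta^*$. Let $u_g^*$ be the exponent $v_g+\zeta r_g$ at $(\delta^*,\tau^*)$. The equality in (9) gives
$$\sum_gw_ge^{u_g^*}=1,\tag{10}$$
and in particular $u_g^*\le\log(1/w_g)$.

We evaluate the program at $(\theta\delta^*,\theta\tau^*)$. Fix $g,i$, and put $u=\theta u_g^*$ and $\rho=\theta\zeta r_g(\delta^*)\ge0$. At this point $v=v_g$ and $y=y_{gi}$ satisfy, by (8),
$$v=u-\rho,\qquad y^2\le\rho/100.$$
It follows that
$$v+\sigma(y)\le u+a^2\le\theta\log(1/w_g)+1/16.$$
This implies (7) for heavy groups because $\theta\Lambda\le1/2$. It implies (7) for light groups because $\theta\le1/100$ and $\log(1/w_g)\ge1$.

Now let $g$ be heavy. Then $u\le1/2$ and $2-v\ge1+\rho$. With $\psi(x)=x+\frac98x^2$, (4) gives
$$\chi(v,y)\le1+\psi(\bar v)+0.09\min\{1,\rho\}+a^2(17+8|v|).$$
We claim that
$$\psi(\bar v)+0.09\min\{1,\rho\}\le\theta(e^{u_g^*}-1).$$
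If $v\le-1/4$, the left side is at most $-23/128+0.09<-\theta$, which suffices.

If $v>-1/4$, then $|u|\le1/2$. Since $\psi'\ge7/16$ on $[-1/4,\infty)$, the left side is at most $\psi(v+\rho)=\psi(u)$. The inequality $e^x\ge1+x+x^2/(2+|x|)$, valid for all real $x$, then gives
$$\theta(e^{u/\theta}-1)\ge u+\frac{u^2}{2\theta+|u|}\ge\psi(u).$$
This proves the claim.

By the claim and (10), the sum over heavy groups in (6) is at most $1+a^2(17+8\max_g|v_g|)$. Choose $a$ so that the second term is at most $\zeta\xi/2$, and choose $\Lambda\ge1$ so that $Ge^{-\Lambda/2}\le\zeta\xi/2$. Then
$$M(\theta\delta^*,\theta\tau^*)\le\mathrm{lse}_\zeta(h(\beta))+\frac{\theta\tau^*}\zeta+J(\beta+\theta\delta^*)+\xi\le(1-\theta)F_\zeta(\beta)+\theta F^*+\xi.\qquad∎$$

The proof of Proposition 2 uses the following lemma.

**Lemma 2.** *Consider a hinge program with objective $M$, feasible set $P=\{x:\ell_j(x)\le0\text{ for all }j\}$, and $m$ terms and constraints. Suppose its coefficients and the points of $P$ are polynomially large. Suppose also that we know $x^\circ$ with $\ell_j(x^\circ)\le-1$ for all $j$. Then a feasible point within $\xi$ of optimal can be obtained by solving, to error $\xi$, one LAD regression in the same variables with $O(m)$ rows and polynomially large entries.*

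*Proof.* Put $e(x)=\sum_j\ell_j(x)_+$ and take $C\ge\max_PM-\min_PM$. For any $x$, the point
$$x'=\frac{x+e(x)x^\circ}{1+e(x)}$$
lies in $P$, and convexity gives $M(x')\le M(x)+Ce(x)$.

Using $t_+=(t+|t|)/2$, write $M(x)+Ce(x)=\ell(x)+\|Zx-b\|_1$ with $\ell$ affine. Take $C'\ge\max_P|\ell|$. The LAD objective
$$Q(x)=|\ell(x)+C'|+\|Zx-b\|_1$$
is at least $M+Ce+C'$ everywhere and equals $M+C'$ on $P$. If $Q(x)\le\min Q+\xi$, then $M(x')\le Q(x)-C'\le\min_PM+\xi$. ∎

**Proof of Proposition 2.** Proposition 1 and Lemma 2 give the cost of a round. We allow the LAD solver to fail with probability $1/4$.

Let $\Delta_k$ be the optimality gap after $k$ rounds. It never increases. Conditionally on the past, Proposition 1 gives $\Delta_{k+1}\le(1-\theta)\Delta_k+2\xi$ with probability at least $1/2$. Hence
$$\mathbb E\Delta_K\le e^{-\theta K/2}\Delta_0+4\xi/\theta.$$
Since $1/\theta=O(\kappa L+\log(W/\xi))$, a polynomially small $\xi$ and $K=\tilde O(\kappa)$ make this at most $\epsilon/3$. Markov's inequality completes the proof. ∎

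**Proof of Corollary 1.** Put $C=1+2R\|c\|_1/\epsilon$. Apply Proposition 2 with $\zeta=\infty$ and $\lambda=0$ to the losses $c^\top\beta$ and $c^\top\beta+Cq_g(\beta)$, $g=1,\dots,G$. They satisfy (3) with $\kappa=1$. An $\epsilon$-solution satisfies
$$c^\top\beta+C\max_gq_g(\beta)_+\le\mathrm{OPT}+\epsilon.$$
Both claims follow, since $\mathrm{OPT}-c^\top\beta\le2R\|c\|_1$. ∎

**Proof of Theorem 2.** Every event said to hold with high probability can be given an arbitrarily small inverse-polynomial failure probability by adjusting constants. We assume all of them.

*Step 1: fixing a level.* It suffices to give a procedure that, for a level $\Gamma\ge F^*+\epsilon$, returns $\beta\in\Omega$ with $F_\infty(\beta)\le\Gamma+\epsilon$. Indeed, we can run it at any level, abort it at its time bound and check its output. Bisection then gives a $3\epsilon$-solution with $\tilde O(1)$ calls.

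Put $d=p+1$, $x=(\beta,t)$ and $f_g(x)=h_g(\beta)-t$. For a sufficiently large polynomial bound $U$, let
$$\mathcal K=\{x:\ \beta\in\Omega,\ \|x\|\le U,\ t+J(\beta)\le\Gamma\}.$$
The point $x^\circ=(\beta^*,\max_gh_g(\beta^*)+\epsilon/2)$ has slack at least $\epsilon/2$ in the level constraint and in all constraints $f_g\le0$. All functions involved have polynomially large Lipschitz constants on the ball of radius $2U$. Thus the points of $\mathcal K$ satisfying all constraints $f_g\le0$ include a ball of polynomially small radius.

*Step 2: barriers.* Let $0<\nu\le\epsilon$ be polynomially small. For a quadratic loss, put $\phi_g=-\log(\nu-f_g)$. For a conic loss, write $f_g=\|z\|-u$ with $z,u$ affine in $x$, and put $\phi_g=-\log((u+\nu)^2-\|z\|^2)$. In both cases the domain is $\{f_g<\nu\}$.

These are standard self-concordant barriers composed with affine maps. Write $\|\delta\|_{g,x}^2=\delta^\top\nabla^2\phi_g(x)\delta$. For $x$ in the domain and $r=\|y-x\|_{g,x}$, the following hold (Nesterov, 2004, Theorems 4.1.5–4.1.7).

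- **(a)** If $r<1$, then $y$ is in the domain and $(1-r)\|\delta\|_{g,x}\le\|\delta\|_{g,y}\le\|\delta\|_{g,x}/(1-r)$ for all $\delta$.
- **(b)** If $y$ is in the domain, then $\phi_g(y)-\phi_g(x)-\nabla\phi_g(x)^\top(y-x)\ge r-\log(1+r)\ge\frac14\min\{1,r^2\}$.

We can write $\nabla^2\phi_g(x)=Q_g(x)^\top Q_g(x)$, where multiplication by $Q_g(x)$ or its transpose costs $O(c_g)$. In the quadratic case, the Hessian is a multiple of $B_g^\top B_g$ plus a positive semidefinite matrix of rank one. In the conic case, the Hessian in $(u,z)$ is a multiple of the identity plus a matrix of rank at most two, and so is its square root.

On $\mathcal K\cap\{f_g\le0\}$ we have $|\phi_g|=O(\log(W/\nu))$, and the Hessian is polynomially large.

*Step 3: the rounds.* Initially give group $g$ the weight $c_g$. In each round $k=0,1,\dots$, draw $m$ groups independently, with probabilities proportional to their weights. Add them to a working set from which nothing is removed. Let $\mathcal S$ be the multiset drawn in round zero, and define
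$$\Psi(x)=\frac{\|x\|^2}{U^2}+\frac1m\sum_{g\in\mathcal S}\phi_g(x).$$
Its values on $\mathcal K_0=\{x\in\mathcal K:f_g(x)\le0\text{ for }g\in\mathcal S\}$ lie in an interval of length $D=O(\log(W/\nu))$.

Let $\bar x_k$ minimize $\Psi$ over the points of $\mathcal K$ that satisfy $f_g\le0$ for all $g$ in the working set. Compute a point $x_k$ within distance $\xi$ of $\bar x_k$ on a fixed grid $\mathcal N$ of mesh $\xi/(2d)$ in the ball of radius $2U$. Here $\xi$ is polynomially small and is chosen after $\nu$. Thus $\log|\mathcal N|=\tilde O(d)$. To obtain $x_k$, take a feasible approximation to $\bar x_k$, round $\beta$ towards zero and round $t$ downwards. This preserves $\beta\in\Omega$ and $t+J(\beta)\le\Gamma$.

Next find the violators $V_k=\{g:f_g(x_k)\ge\nu\}$. If $f_g(x_k)\le\epsilon$ for all of them, stop, since $x_k$ then gives the required output. Otherwise double their weights.

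We show that the procedure stops by round $T=\lceil11d\log N\rceil$. Let $x^\dagger$ minimize $\Psi$ subject to all constraints. The convex sets
$$\{x\in\mathcal K_0:\ \Psi(x)<\Psi(x^\dagger),\ f_g(x)\le0\},\qquad g=1,\dots,G,$$
have empty intersection. By Helly's theorem, there is a set $\mathcal B$ of at most $d+1\le2d$ groups whose constraints already make $x^\dagger$ optimal on $\mathcal K_0$.

Suppose $V_k\cap\mathcal B=\emptyset$. For small $\xi$, we have $f_g(\bar x_k)\le2\nu$ on $\mathcal B$. With $\eta=4\nu/\epsilon$, the point $y=(1-\eta)\bar x_k+\eta x^\circ$ lies in $\mathcal K_0$ and satisfies the constraints of $\mathcal B$. Also,
$$\Psi(y)\le\Psi(\bar x_k)+\eta D\le\Psi(x^\dagger)+\eta D.$$
Strong convexity gives $\|y-x^\dagger\|\le U\sqrt{\eta D}$. Hence $\|x_k-x^\dagger\|\le\xi+2U\eta+U\sqrt{\eta D}$. For small enough $\nu$ and $\xi$, this implies $\max_gf_g(x_k)\le\epsilon$. So every round except the last doubles a weight in $\mathcal B$.

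On the other hand, $V_k$ contains no member of the working set. In each round, with probability at least $1-|\mathcal N|e^{-m/(4d)}$, the sample contains a violator of every grid point whose violators carry more than a fraction $1/(4d)$ of the weight. For $m=\tilde O(d^2)$, the total weight therefore grows by a factor of at most $1+1/(4d)$ per round, with high probability. After $k$ doubling rounds,
$$2^{k/(2d)}\le Ne^{k/(4d)},$$
which forces $k\le T$.

Vaidya's method (Vaidya, 1996) minimizes a convex function of polynomially large range to polynomially small error, over a convex body with polynomially bounded inner and outer radii. It uses $\tilde O(d)$ calls to separation and first-order oracles and $\tilde O(d^4)$ other operations. By strong convexity, this suffices to compute $x_k$. The working set has $\tilde O(d^3)$ members, so all rounds together cost $\tilde O(d^5\max_gc_g)$. A tree of partial sums supports each draw and each weight update in $O(\log N)$ operations.

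It remains to find all the sets $V_k$ in total time $\tilde O(N+d^2)$.

*Step 4: the iterates move little.* Define
$$e_g(x,y)=\begin{cases}\min\{1,\|y-x\|_{g,x}^2\},&f_g(x)<\nu,\\1,&\text{otherwise},\end{cases}\qquad E(x,y)=\frac1N\sum_gc_g\,e_g(x,y).$$
The sample $\mathcal S$ was drawn with probabilities $c_g/N$. By the multiplicative Chernoff bound, with probability at least $1-|\mathcal N|^2e^{-m/(8d)}$,
$$E(x,y)\le\frac2m\sum_{g\in\mathcal S}e_g(x,y)+\frac1d\qquad\text{for all }x,y\in\mathcal N.\tag{11}$$
Again $m=\tilde O(d^2)$ suffices.

For $j\le k$, the point $\bar x_k$ is feasible in round $j$. Hence $\nabla\Psi(\bar x_j)^\top(\bar x_k-\bar x_j)\ge0$, and (b) gives
$$\frac1m\sum_{g\in\mathcal S}e_g(\bar x_j,\bar x_k)\le4\big(\Psi(\bar x_k)-\Psi(\bar x_j)\big).$$
Take $\xi$ so small that every vector of length at most $\xi$ has local norm at most $1/(4d)$ at $\bar x_j$, for all $g\in\mathcal S$. For these groups, (a) then gives
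$$\|x_k-x_j\|_{g,x_j}\le\tfrac43\Big(\|\bar x_k-\bar x_j\|_{g,\bar x_j}+\frac1{2d}\Big),$$
so $e_g(x_j,x_k)\le4e_g(\bar x_j,\bar x_k)+1/d$. Combining this with (11), we obtain
$$E(x_j,x_k)\le32\big(\Psi(\bar x_k)-\Psi(\bar x_j)\big)+\frac3d,\qquad j\le k.\tag{12}$$

Taking $j=k$ shows that $\sum_{g\in V_k}c_g\le3N/d$. Summed over all rounds, this is $\tilde O(N)$.

Call $[j,k]$ *dyadic* if $k-j$ is a power of two dividing $j$. For dyadic intervals of one length, the differences of $\Psi$ in (12) telescope. There are at most $l=1+\lceil\log_2T\rceil$ lengths, so
$$\sum_{[j,k]\text{ dyadic}}E(x_j,x_k)\le l\,(32D+3T/d)=\tilde O(1).\tag{13}$$

*Step 5: finding the violators.* To *refresh* group $g$ in round $k$ is to evaluate $f_g(x_k)$ and set its reference time $k_g$ to $k$. Refresh all groups in round zero. Put $\alpha=1/(4l)$. In round $k\ge1$, refresh the members of $V_{k-1}$. Also refresh every other group for which some dyadic interval $[j,k]$ with $j\ge k_g$ satisfies
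$$\|x_k-x_j\|_{g,x_{k_g}}\ge\alpha.\tag{14}$$

A group that is not refreshed was not a violator at time $k_g$. The interval $[k_g,k]$ is a union of at most $2l$ dyadic intervals, and (14) failed on each. Thus
$$\|x_k-x_{k_g}\|_{g,x_{k_g}}\le1/2.\tag{15}$$
By (a), the group is not in $V_k$. The refreshes therefore determine $V_k$ exactly.

To detect (14), keep one balanced binary tree for each dyadic length, with a leaf for each group. When $[j,k]$ is tested, its tree holds the groups outside $V_{k-1}$ with $k_g\le j$. The leaf of such a group stores $\Xi_gQ_g(x_{k_g})$, where $\Xi_g$ is an independent standard Gaussian matrix with $\tilde O(1)$ rows. Other leaves store zero, and each internal node stores the sum of its children.

A refreshed group is deleted from all trees. It is inserted into each tree when that tree's next interval begins, possibly in the same round, unless it is then a violator. Since $c_g\ge d$, a refresh costs $\tilde O(c_g)$ including all these updates.

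Put $\delta=x_k-x_j$. Define the *mass* of a node as the sum of $\|\delta\|^2_{g,x_{k_g}}$ over the groups held below it. The node's matrix applied to $\delta$ has independent centered Gaussian coordinates whose variance is this mass. In $\tilde O(d)$ operations we therefore estimate the mass within a factor of two, with high probability.

Starting at the root, open every node reached whose estimate is at least $\alpha^2/2$. At an open internal node, examine both children. At an open leaf, test (14) exactly. Every group satisfying (14) is found.

An open node has mass at least $\alpha^2/4$. For each group held in the tree, (15) holds at time $j$, so (a) gives
$$\min\{1,\|\delta\|^2_{g,x_{k_g}}\}\le4e_g(x_j,x_k).$$
Consequently, the sum of $e_g(x_j,x_k)$ below any open node is at least $\alpha^2/16$. Nodes at the same depth have disjoint sets of leaves, and $c_g\ge d$. The search, its exact tests and the resulting refreshes thus cost
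$$\tilde O\big(d+\alpha^{-2}N\,E(x_j,x_k)\big).$$
By (13) and the bound on violators following (12), the total is $\tilde O(N+d^2)$.

Finally, the queries do not adapt to the Gaussian matrices. Consider the ideal run in which (14) is always decided exactly. Its iterates, reference times and queries are independent of these matrices. A union bound shows that, with high probability, all estimates along this run are accurate. On that event the actual run coincides with the ideal one. ∎

**Proof of Corollary 2.** We use sparse subspace embeddings (Nelson and Nguyen, 2013; Cohen, 2016). For each $g$ there is a random matrix $\Pi_g$ with $\tilde O(p)$ rows and $\tilde O(1)$ nonzero entries per column such that, with high probability,
$$\tfrac23\|X_g\delta\|\le\|\Pi_gX_g\delta\|\le\tfrac43\|X_g\delta\|\qquad\text{for all }\delta.$$
Put $B_g=\frac32\Pi_gX_g/\sqrt{n_g}$ if $n_g>p$, and $B_g=X_g/\sqrt{n_g}$ otherwise. Then (3) holds with $\kappa=4$. Each $B_g$ has $\tilde O(\min\{n_g,p\})$ rows and $\tilde O(\min\{\mathrm{nnz}(X_g),p^2\})$ nonzero entries.

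Forming these matrices, or evaluating all the original losses and gradients, costs $\tilde O(\mathrm{nnz}(X)+n+Gp)$. Proposition 2 and the LAD solver now give the second claim.

For the first claim, repeatedly use Theorem 2 to minimize, over $\beta+\delta\in\Omega$,
$$\max_g\big\{h_g(\beta)+\nabla h_g(\beta)^\top\delta+\|B_g\delta\|^2\big\}+J(\beta+\delta).$$
By (3), this function is at least $F_\infty(\beta+\delta)$. At $\delta=(\beta^*-\beta)/4$ it is at most $\frac34F_\infty(\beta)+\frac14F^*$. Hence $O(\log(W/\epsilon))$ calls, each with error $\epsilon/8$ and amplified success probability, give an $\epsilon$-solution. In each call $N=\tilde O(\mathrm{nnz}(X)+Gp)$ and $\max_gc_g=\tilde O(p^2)$. ∎

## References

Adil, D., Kyng, R., Peng, R. and Sachdeva, S. (2019). Iterative refinement for $\ell_p$-norm regression. *SODA*.

Ahmadi, A. A. and Hall, G. (2017). Sum of squares basis pursuit with linear and second order cone programming. *Contemporary Mathematics* 685.

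Ailon, N. and Chazelle, B. (2009). The fast Johnson–Lindenstrauss transform and approximate nearest neighbors. *SIAM Journal on Computing* 39.

Ben-Tal, A. and Nemirovski, A. (2001). On polyhedral approximations of the second-order cone. *Mathematics of Operations Research* 26.

van den Brand, J., Lee, Y. T., Sidford, A. and Song, Z. (2020). Solving tall dense linear programs in nearly linear time. *STOC*.

van den Brand, J., Lee, Y. T., Liu, Y. P., Saranurak, T., Sidford, A., Song, Z. and Wang, D. (2021). Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. *STOC*. arXiv:2101.05719.

Bühlmann, P. and Meinshausen, N. (2016). Magging: maximin aggregation for inhomogeneous large-scale data. *Proceedings of the IEEE* 104.

Clarkson, K. L. (1995). Las Vegas algorithms for linear and integer programming when the dimension is small. *Journal of the ACM* 42.

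Clarkson, K. L. and Woodruff, D. P. (2013). Low rank approximation and regression in input sparsity time. *STOC*.

Cohen, M. B. (2016). Nearly tight oblivious subspace embeddings by trace inequalities. *SODA*.

Liu, Y. P., Peng, R., Tang, C., Weng, A. and Yang, J. (2025). Adaptive matrix sparsification and applications to empirical risk minimization. arXiv:2512.02003.

Lund, A., Mogensen, S. W. and Hansen, N. R. (2018). Soft maximin estimation for heterogeneous data. arXiv:1805.02407.

Manoj, N. S. and Patel, K. K. (2026). Distributionally robust linear regression with block Lewis weights. arXiv:2607.00252.

Meinshausen, N. and Bühlmann, P. (2015). Maximin effects in inhomogeneous large-scale data. *Annals of Statistics* 43.

Nelson, J. and Nguyen, H. L. (2013). OSNAP: faster numerical linear algebra algorithms via sparser subspace embeddings. *FOCS*.

Nesterov, Y. (2004). *Introductory Lectures on Convex Optimization*. Kluwer.

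Nesterov, Y. and Nemirovskii, A. (1994). *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM.

Vaidya, P. M. (1996). A new algorithm for minimizing convex functions over convex sets. *Mathematical Programming* 73.
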